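\documentclass[a4paper,11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\def\IC{\mathrm{IC}}
\def\sH{\mathsf{H}}
\def\tP{\tilde{P}}
\def\tH{\tilde{H}}
\def\tE{\tilde{\mathbb{E}}}
\def\cS{\mathcal{S}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\cD{\mathcal{D}}
\allowdisplaybreaks

\begin{document}
\title{Set Disjointness via Interactive Channel Simulation:\\ The Exact Constant for Every Error Probability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we determine the randomized communication complexity of set disjointness, up to lower order terms, for every fixed error probability. Two terminals hold subsets of an $n$-element set and must decide, with unrestricted interaction, whether the subsets meet. Braverman, Garg, Pankratov and Weinstein found the leading constant $0.4827\ldots$ in the limit of vanishing error. For a fixed error $\epsilon$, Dagan, Filmus, Hatami and Li found the order of the saving and conjectured an expression for the constant. We show that their expression is correct once $\epsilon$ is replaced by $\epsilon/(1-\epsilon)$, and we evaluate it in terms of one ordinary differential equation. At the customary error $1/3$ the constant is numerically $0.160$. We also solve the problem for sets of size $k\ll n$, where about $1.13k$ bits are needed at error $1/3$. The protocol simulates a noisy AND channel by the output statistics of random binning. The converse extracts a simulation of that channel from an arbitrary protocol after conditioning on its answer.
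\end{abstract}

\section{Introduction}
The number of bits needed to decide whether two remote sets intersect is a basic quantity of communication complexity. Kalyanasundaram and Schnitger \cite{KS} and Razborov \cite{Raz} proved that it is linear in the size $n$ of the universe, even when an error probability $\epsilon<1/2$ is allowed. Bar-Yossef et al.\ \cite{BJKS} gave an information theoretic proof. The dependence on the error is known up to constant factors from the work of Braverman and Moitra \cite{BM} and of G\"o\"os and Watson \cite{GW}. For sets of size at most $k$, H{\aa}stad and Wigderson \cite{HW} showed that $O(k)$ bits suffice.

The first exact constants are due to Braverman, Garg, Pankratov and Weinstein \cite{BGPW}. As $\epsilon\to0$, the number of bits per coordinate tends to $0.4827\ldots$, and for small sets the number of bits per element tends to $2/\ln2$. Dagan, Filmus, Hatami and Li \cite{DFHL} showed that a positive error saves $\Theta(h_b(\epsilon))$ bits per coordinate. Their upper bound goes through the information complexity of the AND of two bits with one-sided error $\epsilon$, and they conjectured that this quantity is the exact constant. To our knowledge, neither the constant nor the conjectured quantity was known for any $0<\epsilon<1/2$. Here we find both.

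We treat the problem as one of channel simulation, in the sense of Yassaee, Gohari and Aref \cite{YGA}. The channel has two input bits and reports their AND, except that it misses a one with probability $\delta$. A simulation that is accurate in total variation treats every coordinate correctly, including a lone common element. We obtain such a simulation by applying the binning construction of \cite{YGA,YAG} to individual input sequences. (The compression theorems of \cite{BR,Bra} serve the same purpose in \cite{BGPW,DFHL}.) The converse uses the auxiliary variable of \cite{YGA}, which goes back to Kaspi \cite{Kaspi}: the past of one source together with the future of the other.

Two further steps are needed. First, the information cost of a protocol is too small to give the right answer, so we condition on the answer ``disjoint''. Change of measure is a known route to strong converses \cite{TW}. To keep the number of rounds from entering the bound, we let the past and the future overlap, a device of Braverman, Rao, Weinstein and Yehudayoff \cite{BRWY}. We take the overlap to be of size $o(n)$, so that no constant factor is lost. Second, the single-letter problem is an infimum over protocols with arbitrarily many rounds. We solve it within the concavity framework of Ma and Ishwar \cite{MI} and of \cite{BGPW}. The error introduces a free boundary at which the terminals stop, and we find this boundary.

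Section \ref{sec:problem} fixes the model and Section \ref{sec:main} contains the results. Achievability is proved in Section \ref{sec:ach} and the converse in Section \ref{sec:conv}. The calculus is collected in the appendices.

\textbf{Notation}: Entropies are in nats, and $h_b$ is the binary entropy function. Communication is counted in bits. We identify a subset of $[1:n]$ with its indicator sequence, and the type of $(x^n,y^n)$ is its empirical pmf on $\{0,1\}^2$. For $s>0$, the pmf $\mu_s$ gives masses $\frac{s}{s+2},\frac1{s+2},\frac1{s+2},0$ to $(0,0),(0,1),(1,0),(1,1)$. We put
\[
g(u)=(1+u)\ln(1+u)-u\ln u,\qquad \phi(u,v)=u\,g(v)+v\,g(u),
\]
so that $g'(u)=\ln(1+1/u)$, $g''(u)=-1/(u(1+u))$ and $g(u)-ug'(u)=\ln(1+u)$.

\section{Problem Statement}\label{sec:problem}
Terminal 1 holds $x\subseteq[1:n]$ and terminal 2 holds $y\subseteq[1:n]$. In a deterministic protocol, the transcript so far determines who sends the next bit, and that bit is a function of the transcript and the sender's input. The final transcript determines the answer. A randomized protocol is a distribution over deterministic protocols, so common randomness is free. Its length is the largest number of bits that it ever sends.

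\begin{definition}
$R_n(\epsilon_0,\epsilon_1)$ is the least length of a randomized protocol that errs with probability at most $\epsilon_0$ on every disjoint pair, and with probability at most $\epsilon_1$ on every intersecting pair. $R_{n,k}(\epsilon_0,\epsilon_1)$ is defined in the same way for inputs with $|x|,|y|\le k$.
\end{definition}

We assume that $\epsilon_0\ge0$, $\epsilon_1>0$ and $\epsilon_0+\epsilon_1<1$. The usual complexity with error $\epsilon$ is $R_n(\epsilon,\epsilon)$.

\begin{definition}
A $\delta$-test $\pi$ is a protocol on two bits $X,Y$ with finitely many messages $F=(F_1,\dots,F_r)$ over finite alphabets. The message $F_j$ is drawn from a pmf that depends on $F^{j-1}$ and on $X$ (for odd $j$) or $Y$ (for even $j$). Some transcripts are marked as accepting. They must have total probability at least $1-\delta$ on the input $(1,1)$, and zero on the other inputs. For $(X,Y)\sim\nu$, let
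\[
\IC_\nu(\pi)=I(X;F|Y)+I(Y;F|X),\qquad \IC(\nu,\delta)=\inf_{\delta\text{-tests }\pi}\IC_\nu(\pi).
\]
\end{definition}

\begin{remark}
$\IC_\nu(\pi)$ is the sum rate in \cite{YGA} when common randomness is unlimited. The expression proposed in \cite{DFHL} is the supremum of $\IC(\nu,\epsilon)/\ln2$ over all $\nu$ with $\nu(1,1)=0$.
\end{remark}

\section{Main Results}\label{sec:main}
Let $\ell(u,v)=\frac{\ln(1+u)-\ln(1+v)}{u-v}$, with $\ell(v,v)=\frac1{1+v}$. For $\theta>0$, let $U=U_\theta$ be the solution on $(0,\theta]$ of
\begin{equation}\label{eq:ode}
U'(v)=-\frac{U(1+U)}{v}\,\ell(U,v),\qquad U(\theta)=\theta .
\end{equation}
It exists and is strictly decreasing (Appendix \ref{apx:V}). For $0<s\le\theta$ and $0<\delta\le1$ define
\begin{equation}\label{eq:J}
J_\theta(s)=2\int_0^s v\,[g'(v)-g'(U_\theta(v))]\,dv,\qquad
\Gamma(s,\delta)=\sup_{\theta\ge s}\,[J_\theta(s)-\delta J_\theta(\theta)],
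\end{equation}
and
\[
C(\delta)=\frac1{\ln2}\,\sup_{s>0}\frac{\Gamma(s,\delta)}{s(s+2)} .
\]
We have $0<J_\theta(s)\le2s$, so $C$ is a finite supremum of affine functions. It is therefore convex, and continuous on $(0,1)$. It is positive there and $C(1)=0$, so it is strictly decreasing.

\begin{theorem}[Set disjointness]\label{thm:dense}
With $\delta=\epsilon_1/(1-\epsilon_0)$,
\[
\lim_{n\to\infty}\frac1n R_n(\epsilon_0,\epsilon_1)=C(\delta).
\]
\end{theorem}

\begin{theorem}[Small sets]\label{thm:sparse}
Let $\epsilon_0>0$ and $\delta=\epsilon_1/(1-\epsilon_0)$. If $k\to\infty$ and $n/k\to\infty$, then
\[
\frac1kR_{n,k}(\epsilon_0,\epsilon_1)\to C^*(\delta):=\frac{2(1-e^{-\tau})}{\ln2},
\quad\text{where}\quad
\int_\tau^\infty\frac{2\,dt}{(1+t)e^t-1}=\ln\frac1{1-\delta}.
\]
\end{theorem}

\begin{theorem}[The noisy AND channel]\label{thm:and}
For $s>0$ and $0<\delta<1$,
\[
\IC(\mu_s,\delta)=\frac{\Gamma(s,\delta)}{s(s+2)},\qquad\sup_{\nu:\,\nu(1,1)=0}\IC(\nu,\delta)=C(\delta)\ln2 .
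\]
\end{theorem}

\begin{corollary}
For $0<\epsilon<1/2$, we have $R_n(\epsilon,\epsilon)=C\big(\frac{\epsilon}{1-\epsilon}\big)n+o(n)$. The expression of \cite{DFHL} equals the strictly larger number $C(\epsilon)$, which is the exact constant for $R_n(0,\epsilon)$.
\end{corollary}

\begin{remark}
The error $1/3$ corresponds to $\delta=1/2$. Numerical evaluation gives $C(1/2)\approx0.160$, attained near $s=1.5$ and $\theta=1.95$, and $C^*(1/2)\approx1.13$. These decimals are not certified, and the proofs do not use them.
\end{remark}

\subsection{The role of the error probabilities}
\begin{enumerate}
\item The two errors enter only through $\delta$. Up to constant factors this was found in \cite{GW}. In our protocol the allowance $\epsilon_0$ is spent by answering ``intersecting'' with that probability, whatever the inputs are. If this coin is tossed first, the information cost drops by the factor $1-\epsilon_0$ while the length does not. This is why the converse has to condition on the answer.
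\item The constants of \cite{BGPW} are limiting cases. Since $U_\theta\ge\theta$, we have
\[
\sup_\theta J_\theta(s)=2\int_0^s vg'(v)\,dv=s^2\ln(1+1/s)+s-\ln(1+s).
\]
This gives $C(0^+)=0.4827\ldots$. Also $C^*(0^+)=2/\ln2$.
\item The converse only uses inputs with at most one common element. Theorems \ref{thm:dense} and \ref{thm:sparse} therefore hold under the promise $|x\cap y|\le1$ as well.
\end{enumerate}

\section{Achievability}\label{sec:ach}
\subsection{Random binning for individual sequences}
\subsubsection{Description of the technique}
In \cite{YGA}, each sequence of messages has a bin index that is shared and a bin index that is sent. The shared index has rate below the sender's conditional entropy. It is thus almost uniform, and common randomness can supply it in advance. The sent index raises the total rate above the receiver's conditional entropy, which allows decoding. Only the difference of the two entropies is paid for. We need this for fixed inputs rather than i.i.d.\ inputs, so we give the proof.

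\subsubsection{Main tools}
\begin{lemma}\label{le:sim}
For every test $\pi$, pmf $\nu$ and $\eta>0$, there are $\gamma>0$ and, for large $n$, a protocol of length at most $n(\IC_\nu(\pi)+\eta)/\ln2$ with the following property. On every input whose type is within $\gamma$ of $\nu$, the protocol can be coupled with independent runs of $\pi$ on the $n$ coordinates, so that both terminals output the transcripts of those runs with probability $1-o(1)$. The term $o(1)$ is uniform in the input.
\end{lemma}
\begin{proof}
Let $p_j$ be the conditional pmf of $F_j$ in $\pi$. Let $h_j$ and $h_j'$ be the entropies of $F_j$ under $\nu$, given $F^{j-1}$ and the bit of the sender or of the receiver, respectively. Then $h'_j\ge h_j$ and $\IC_\nu(\pi)=\sum_j(h_j'-h_j)$. Put $\xi=\eta/(5r)$. Choose a strictly positive pmf $q_j$ of $F_j$, conditional on $F^{j-1}$ and the receiver's bit, with $\mathbb E[-\ln q_j]<h_j'+\xi$.

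For each $j$, the common randomness assigns to every sequence $f_j^n$ two independent uniform bin indices. They have
\[
\tilde N_j=\lceil e^{n(h_j-2\xi)}\rceil\quad\text{and}\quad N_j=\lceil e^{n(h_j'-h_j+4\xi)}\rceil
\]
possible values. Given both indices, the receiver looks for a unique sequence that has these indices and satisfies $q_j^n\ge e^{-n(h_j'+\xi)}$.

\emph{Protocol A.} Run $\pi$ independently on each coordinate, and give both indices of $F_j^n$ to the receiver.

\emph{Protocol B.} The first index is drawn uniformly by the common randomness. The sender draws $F_j^n$ from $p_j^n$ conditioned on this index (arbitrarily, if the index has mass zero), and sends the second index. This protocol has the stated length.

In Protocol A, $-\ln p_j^n$ and $-\ln q_j^n$ are sums of independent bounded terms, and their means are linear in the type. For small $\gamma$, Chebyshev's inequality shows that with probability $1-o(1)$,
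\begin{equation}\label{eq:typ}
p_j^n\le e^{-n(h_j-\xi)}\quad\text{and}\quad q_j^n\ge e^{-n(h_j'+\xi)}\qquad\text{for all }j.
\end{equation}
At most $e^{n(h_j'+\xi)}$ sequences pass the receiver's threshold. Decoding therefore fails with probability at most $e^{-n\xi}+o(1)$ in each round.

Given identical and correctly decoded earlier rounds, the two protocols differ in round $j$ only through the law of the first index. If $\tilde N_j=1$ there is no difference. Otherwise $\tilde N_j\le2e^{n(h_j-2\xi)}$. Let $\zeta$ be the conditional mass of the sequences that violate the first bound in \eqref{eq:typ}. Bounding the variance of the remaining mass in each bin shows that the expected $\ell_1$ distance of the first index from uniform is at most
\[
2\zeta+\big(\tilde N_je^{-n(h_j-\xi)}\big)^{1/2}.
\]
This is $o(1)$ on average over the earlier rounds. Coupling the $r$ rounds one after another proves the lemma.
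\end{proof}

\begin{lemma}\label{le:detect}
Let $\cT$ be a compact set of pmfs and let $\eta>0$. For large $n$ there is a protocol of length at most $n(\sup_{\nu\in\cT}\IC(\nu,\delta)+\eta)/\ln2$ such that, uniformly over inputs with type in $\cT$, the terminals agree on a set $\cD\subseteq x\cap y$ with probability $1-o(1)$, and each given element of $x\cap y$ lies in $\cD$ with probability at least $1-\delta-o(1)$.
\end{lemma}
\begin{proof}
For each $\nu\in\cT$ choose a $\delta$-test within $\eta/3$ of optimal, and let $\gamma_\nu$ be given by Lemma \ref{le:sim} with tolerance $\eta/3$. Cover $\cT$ by finitely many balls with centers $\nu$ and radii $\gamma_\nu/3$. The terminals estimate the type by exchanging their bits at $\lceil\sqrt n\rceil$ common random positions. With probability $1-o(1)$, some center $\nu$ is within $2\gamma_\nu/3$ of the estimate, and every such center is within $\gamma_\nu$ of the type. They simulate the test of the first such center, and take $\cD$ to be the set of accepting coordinates.
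\end{proof}

\subsection{Achievability proof of Theorem \ref{thm:and}}
Fix $\theta$, and write $U=U_\theta(v)$, $J=J_\theta$ and $\kappa=J_\theta(\theta)$. Define a symmetric function $V$ on $(0,\infty)^2$ by setting, for $u\ge v$,
\begin{equation}\label{eq:V}
V(u,v)=\begin{cases}u\,g(v)+v\,[g(U)+(u-U)g'(U)]-\kappa,& v<\theta\text{ and }u\le U,\\ \phi(u,v)-\kappa,&\text{otherwise.}\end{cases}
\end{equation}
In the first case $V$ is affine in $u$, with slope $m(v)=g(v)+vg'(U)$. The next lemma is proved in Appendix \ref{apx:V}.

\begin{lemma}\label{le:V}
\begin{enumerate}
\item For $v\le\theta$, we have $V(v,v)=\phi(v,v)-J(v)$ and $\frac{d}{dv}V(v,v)=2m(v)$.
\item $\max\{0,\phi-\kappa\}\le V\le\phi$.
\item $V$ is concave in each variable separately.
\end{enumerate}
\end{lemma}

\emph{Part (1): the test.} Fix $s$ and $\delta$. We first choose $\theta>s$ such that
\begin{equation}\label{eq:theta}
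\int_0^s\frac{2\,dv}{U_\theta(v)-v}=\ln\frac1{1-\delta}.
\end{equation}
Since $U_\theta(v)-v\ge\theta-s$, the integral is continuous in $\theta>s$ and vanishes as $\theta\to\infty$. As $\theta\downarrow s$ it tends to infinity by Fatou's lemma, because $U_s(v)-v=O(s-v)$ near $s$. So a solution exists.

Take a large $N$, and for $v_i=is/N$ put
\[
U_i=U(v_i),\qquad a_i=\frac{v_i-v_{i-1}}{U_i-v_{i-1}}.
\]
The test runs through the stages $i=N,N-1,\dots,1$. In each stage terminal 1 speaks and then terminal 2. A terminal says ``stop'' with probability $a_i$ if its bit is $1$, and with probability $a_iU_i/v_i$ if its bit is $0$. The test ends at the first stop, and accepts if there is none. We have
\begin{equation}\label{eq:split}
1-a_iU_i/v_i=(1-a_i)\,v_{i-1}/v_i .
\end{equation}
Hence the probabilities are valid, and a terminal that holds $0$ stops at stage $1$ at the latest. This is a noisy form of the buzzer protocol of \cite{BGPW}, in which a terminal that holds $1$ never stops.

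On the input $(1,1)$, the probability of reaching the stage with $v_i\approx v$ tends to
\[
\sigma(v)=\exp\Big(-\int_v^s\frac{2\,dt}{U(t)-t}\Big).
\]
The test accepts with probability tending to $\sigma(0)=1-\delta$.

\emph{Part (2): its cost.} A transcript $f$ has likelihood of the form $\alpha(x)\beta(y)$. Put $u=s\alpha(0)/\alpha(1)$ and $v=s\beta(0)/\beta(1)$. Under $\mu_s$, the contribution of $f$ to $H(X|Y,F)+H(Y|X,F)$ is
\[
\frac{\alpha(1)\beta(1)\,\phi(u,v)}{s(s+2)} .
\]
By \eqref{eq:split}, a stop at stage $i$ has $(u,v)=(U_i,v_i)$ or $(v_{i-1},U_i)$. The accepting transcript contributes nothing. The ratio $\phi(u,v)/(u-s)$ is bounded for $u\ge\theta$ and $v\le s$. By bounded convergence, the sum of the numerators therefore tends to
\[
\int_0^s\frac{2\sigma(v)\,\phi(U,v)}{U-v}\,dv .
\]
By \eqref{eq:V}, $\phi(U,v)=V(v,v)+\kappa+(U-v)m(v)$. So by Lemma \ref{le:V}, the integrand is the derivative of $\sigma(v)(V(v,v)+\kappa)$, and the integral equals $V(s,s)+\delta\kappa$. Also $H(X|Y)+H(Y|X)=\phi(s,s)/(s(s+2))$. The cost of the test thus tends to
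\[
\frac{J(s)-\delta\kappa}{s(s+2)}\le\frac{\Gamma(s,\delta)}{s(s+2)} .
\]
To make the acceptance probability at least $1-\delta$, we mix the test, with a vanishing probability, with the test that announces both bits. This proves $\IC(\mu_s,\delta)\le\Gamma(s,\delta)/(s(s+2))$.

\emph{Part (3): other input distributions.} Let $\nu$ have $\rho=\nu(1,1)<1$, and put $b=(\nu(0,1)+\nu(1,0))/2$ and $s=\nu(0,0)/b$. We claim that
\begin{equation}\label{eq:gen}
\IC(\nu,\delta)\le b\,\frac{\Gamma(s,\delta)}{s}+2h_b(\rho)\le C(\delta)\ln2+2h_b(\rho),
\end{equation}
where $b\,\Gamma/s$ is read as zero if $b=0$ or $s=0$.

Let $\mu$ be $\nu$ conditioned on $(X,Y)\ne(1,1)$. Conditioning both mutual informations on the indicator of this event gives $\IC_\nu(\pi)\le(1-\rho)\IC_\mu(\pi)+2h_b(\rho)$. If $b=0$ or $s=0$, each bit determines the other under $\mu$, and $\IC_\mu(\pi)=0$. Otherwise, note that $I(X;F|Y)=H(F|Y)-H(F|X,Y)$ is concave in the input pmf, and so is $I(Y;F|X)$. Thus $\IC(\cdot,\delta)$ is concave. It is also invariant under exchanging the terminals, so $\IC(\mu,\delta)\le\IC(\mu_s,\delta)$. Since $(1-\rho)/(s+2)=b$, the claim follows.

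\subsection{Achievability proof of Theorem \ref{thm:dense}}
Fix $0<\delta'<\delta$ and a small $\rho>0$. The terminals first compare their bits at $\lceil\sqrt n\rceil$ random positions. If $|x\cap y|>\rho n$, this finds a common element with probability $1-o(1)$. They then apply Lemma \ref{le:detect} with $\delta'$ and $\cT=\{\nu:\nu(1,1)\le\rho\}$. Terminal 1 names an element of $\cD$, if there is one, and both terminals announce their bits there.

If a common element has been confirmed, the answer is ``intersecting''. Otherwise it is ``intersecting'' with probability $\epsilon_0$. The error is $\epsilon_0$ on disjoint inputs, and at most $(1-\epsilon_0)(\delta'+o(1))\le\epsilon_1$ on the others. By \eqref{eq:gen}, the length is at most $nC(\delta')+n(2h_b(\rho)+\eta)/\ln2+o(n)$. Now let $\rho,\eta\to0$ and $\delta'\uparrow\delta$.

\subsection{Achievability proof of Theorem \ref{thm:sparse}}
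The following limit is computed in Appendix \ref{apx:limit}.
\begin{lemma}\label{le:limit}
$\Gamma(s,\delta)/s\to C^*(\delta)\ln2$ as $s\to\infty$.
\end{lemma}
We also use the theorem of \cite{HW}: for every $\eta>0$ there is $c_\eta$ such that disjointness of sets of size at most $k$ can be decided with error $\eta$ and $c_\eta k$ bits, in any universe. When we call this protocol, a terminal whose set exceeds the stated size bound discards elements. Fix $0<\delta'<\delta$, then a small $\eta$, then a large integer $M$.
\begin{enumerate}
\item Keep each element of the universe with probability $1/M$, and call \cite{HW} on the kept elements with size bound $2k/M$. If $|x\cap y|\ge\sqrt k$, an intersection is reported with probability at least $1-\eta-o(1)$.
\item Map the whole universe at random into $[1:Mk]$. Apply Lemma \ref{le:detect} to the images of $x$ and $y$, with $\delta'$, tolerance $\eta/M$, and
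\[
\cT=\{\nu:\ \nu(1,1)\le M^{-3/2},\ \nu(0,1)\le1/M,\ \nu(1,0)\le1/M\}.
\]
\item Call \cite{HW} with size bound $k/\sqrt M$ on the elements that are mapped into $\cD$.
\end{enumerate}
Suppose that $|x\cap y|<\sqrt k$. The number of pairs in $x\times y$ with equal images has mean at most $\sqrt k+k/M$. For large $k$ it is at most $k/\sqrt M$, except with probability $2/\sqrt M$. In that case the type in step 2 lies in $\cT$, and the size bound in step 3 holds whenever step 2 succeeds. So any intersection is missed with probability at most $\delta'+\eta+2/\sqrt M+o(1)$. On disjoint inputs, an intersection is reported with probability at most $2\eta$.

The answer is ``intersecting'' if an intersection was reported, and otherwise with probability $\epsilon_0-2\eta$. Both error requirements then hold for small $\eta$ and large $M$. On $\cT$ we have $b\le1/M$ and $s\ge M-3$. By \eqref{eq:gen}, the length divided by $k$ is at most
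\[
\frac1{\ln2}\Big(\sup_{s\ge M-3}\frac{\Gamma(s,\delta')}{s}+2Mh_b(M^{-3/2})+\eta\Big)+\frac{3c_\eta}{\sqrt M}+o(1).
\]
Let $M\to\infty$, then $\eta\to0$, then $\delta'\uparrow\delta$. Lemma \ref{le:limit} completes the proof.

\section{Converse}\label{sec:conv}
We first build a potential that no message can increase on average. We then show that this remains nearly true for one coordinate of a long protocol conditioned on its answer. Throughout, $0<s\le\theta$ are fixed, $\mu=\mu_s$, and $V,J,\kappa$ are as in \eqref{eq:V}.

\subsection{The potential}
For a nonnegative vector $w=(w_{00},w_{01},w_{10})$, let $\sH(w)$ be its total mass times the value of $H(X|Y)+H(Y|X)$ under the normalized pmf. If all entries are positive, put $u=w_{00}/w_{10}$, $v=w_{00}/w_{01}$ and $\lambda=w_{01}w_{10}/w_{00}$. Then $\sH(w)=\lambda\phi(u,v)$, and we define
\[
\Phi(w)=\lambda\,[\phi(u,v)-V(u,v)].
\]
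If some entry vanishes, we define $\Phi(w)=0$. Finally, let $\Psi=\sH-\Phi$. All three functions are homogeneous of degree one. By Lemma \ref{le:V},
\begin{equation}\label{eq:Phimu}
\Phi(\mu)=\frac{J(s)}{s(s+2)} .
\end{equation}

\begin{lemma}\label{le:pot}
\begin{enumerate}
\item $\Psi$ is continuous.
\item If $w_f(x,y)=w(x,y)p(f|x)$, then $\sum_f\Psi(w_f)\le\Psi(w)$. The same holds with $p(f|y)$.
\item If $w(x,y)=\mu(x,y)\alpha(x)\beta(y)$ with $\alpha,\beta\ge0$, then $\Phi(w)\le\kappa\,\alpha(1)\beta(1)/(s(s+2))$.
\end{enumerate}
\end{lemma}
\begin{proof}
For positive $w$, Lemma \ref{le:V} gives $0\le\Phi\le\min\{\sH,\kappa\lambda\}$. Near a point with $w_{00}=0$ we have $\sH\to0$, and near any other boundary point we have $\lambda\to0$. This proves part 1.

By continuity, we may assume in part 2 that $w$ and $p$ are positive. Then $w_f$ has the parameters $\lambda p(f|1)$, $u\,p(f|0)/p(f|1)$ and $v$. Since $\Psi=\lambda V$, the claim is Jensen's inequality for $V(\cdot,v)$ with the weights $p(f|1)$.

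In part 3, either $\Phi(w)=0$, or $w$ is positive and $\lambda=\alpha(1)\beta(1)/(s(s+2))$.
\end{proof}

This already completes Theorem \ref{thm:and}. For a $\delta$-test, let $w_f(x,y)=\mu(x,y)p(f|x,y)$. Part 2 gives $\sum_f\Psi(w_f)\le\Psi(\mu)$. Accepting transcripts have $w_f=0$, so part 3 gives $\sum_f\Phi(w_f)\le\delta\kappa/(s(s+2))$. Therefore, for every $\theta\ge s$,
\[
\IC_\mu(\pi)=\sH(\mu)-\sum_f\sH(w_f)\ge\frac{J(s)-\delta\kappa}{s(s+2)} .
\]

\subsection{Conditioning on the answer}
Consider a deterministic protocol, padded so that its transcript $T=(T_1,\dots,T_L)$ always has $L$ bits. Let $P$ be the law under which the inputs are i.i.d.\ according to $\mu$, and let $p_0$ be the probability of the answer ``disjoint'' under $P$. Let $p_1$ be the probability of that answer when one uniformly chosen coordinate is overwritten by $(1,1)$.

\begin{lemma}\label{le:main}
For every $c>0$, if $p_0\ge c$, then
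\[
\frac{L\ln2}{n}\ge\frac{J(s)-(p_1/p_0)\,\kappa}{s(s+2)}-o(1),
\]
where $o(1)$ depends only on $n,c,s,\theta$.
\end{lemma}
\begin{proof}
Let $\tP$ be $P$ conditioned on the answer ``disjoint'', so that $D(\tP\|P)\le\ln(1/c)$. A tilde marks entropies and expectations under $\tP$.

Let $M=\lfloor\sqrt n\rfloor$. Independently of the inputs, order $[1:n]$ uniformly at random and draw $K$ uniformly from $[0:M-1]$. Let $\cO$ consist of the first $K$ coordinates, and let $Q$ be uniform among the others. Of the remaining coordinates, those before $Q$ form $\cS_X$ and those after $Q$ form $\cS_Y$. Define
\[
Z=(Q,\cO,\cS_X,\cS_Y,X_{\cS_X\cup\cO},Y_{\cS_Y\cup\cO}),\qquad w_{z,t}(x,y)=\tP(Z=z,T=t,X_Q=x,Y_Q=y).
\]
We prove the three bounds
\begin{align}
\sum_{z,t}\sH(w_{z,t})&\ge\sH(\mu)-\frac{L\ln2}{n}-o(1),\label{eq:a}\\
\sum_{z,t}\Phi(w_{z,t})&\le\frac{\kappa\,p_1}{p_0\,s(s+2)},\label{eq:b}\\
\sum_{z,t}\Psi(w_{z,t})&\le\Psi(\mu)+o(1).\label{eq:c}
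\end{align}
Since $\sH=\Phi+\Psi$, these bounds and \eqref{eq:Phimu} imply the lemma.

\emph{Step 1: the entropy bound \eqref{eq:a}.} Its left side is $\tH(X_Q|Y_Q,Z,T)+\tH(Y_Q|X_Q,Z,T)$. Fix the ordering and $K$, and condition the first term further on all of $Y^n$. By the chain rule, its average over $Q$ is at least
\[
\frac{\tH(X^n|X_\cO,Y^n,T)}{n-K}\ge\frac{\tH(X^n|Y^n)-\tH(T|Y^n)-M\ln2}{n}.
\]
The reversed ordering gives the symmetric bound for the second term. Given any prefix of the transcript, the next bit is a function of one of the two inputs. Hence $\tH(T|Y^n)+\tH(T|X^n)\le L\ln2$. Finally,
\[
\tH(X^n|Y^n)\ge\tE\Big[-\sum_i\ln\mu(X_i|Y_i)\Big]-\ln\frac1c\ge nH_\mu(X|Y)-O\big(\sqrt{n/c}\big)-\ln\frac1c .
\]
The last step is the Cauchy--Schwarz inequality, since the sum has variance $O(n)$ under $P$. The same holds for $\tH(Y^n|X^n)$, and \eqref{eq:a} follows.

\emph{Step 2: the error bound \eqref{eq:b}.} Set coordinate $Q$ to an arbitrary $(x,y)\in\{0,1\}^2$, and draw the others from $\mu$. The law of $Z$ does not depend on $(x,y)$. Given $Z$, the unrevealed parts $X_{\cS_Y}$ and $Y_{\cS_X}$ are independent. The inputs that produce a transcript $t$ form a product set. So the probability of $(z,t)$ has the form $\alpha_{z,t}(x)\beta_{z,t}(y)$.

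If $t$ answers ``disjoint'', then $w_{z,t}=\mu\,\alpha_{z,t}\beta_{z,t}/p_0$, and otherwise $w_{z,t}=0$. Since $Q$ is uniform, the sum of $\alpha_{z,t}(1)\beta_{z,t}(1)$ over all $z$ and all $t$ of the first kind is $p_1$. Part 3 of Lemma \ref{le:pot} gives \eqref{eq:b}.

\emph{Step 3: the Markov chains nearly hold under $\tP$.} Let $\mathcal J$ be the set of steps at which terminal 1 speaks. Whether $j\in\mathcal J$ is determined by $T^{j-1}$. Put
\[
e_1=\tE\Big[\ln\frac{\tP(Y_Q|X_Q,Z)}{\mu(Y_Q|X_Q)}+\sum_{j\in\mathcal J}\ln\frac{\tP(T_j|T^{j-1},X_Q,Y_Q,Z)}{\tP(T_j|T^{j-1},X_Q,Z)}\Big],
\]
and define $e_2$ by exchanging the terminals. Each term is an average of divergences, and is nonnegative even when the partition of $[1:n]$ is fixed.

For disjoint sets $\cS$ and $\cO$, let $W=(X_{\cS^c},Y_{\cS\cup\cO})$ and
\[
d(\cS,\cO)=\tE\Big[\ln\frac{\tP(W)}{P(W)}+\sum_{j\in\mathcal J}\ln\frac{\tP(T_j|T^{j-1},W)}{P(T_j|T^{j-1},W)}\Big].
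\]
These are some of the terms in the chain rule for $D(\tP_{W,T}\|P_{W,T})$, so $0\le d\le\ln(1/c)$.

Under $P$, the variables $X_\cS$ and $Y_{\cS^c}$ are independent given $(X_{\cS^c},Y_\cS,T^{j-1})$, by the product structure used in Step 2. Thus for $j\in\mathcal J$, the denominator $P(T_j|T^{j-1},W)$ does not depend on $\cO$. It follows that, for a fixed partition, the expectation that defines $e_1$ equals
\[
d(\cS_Y,\cO\cup\{Q\})-d(\cS_Y,\cO).
\]
Let $\bar d(a,i)$ be the average of $d$ over all disjoint pairs of sizes $a$ and $i$. Given $|\cS_Y|=a$ and $K=i$, the partition is uniform, and the difference has mean $\bar d(a,i+1)-\bar d(a,i)\ge0$. Each possible pair $(a,i)$ has probability $1/(M(n-i))$. For each of the $n$ values of $a$, the sum over $i$ telescopes. Hence
\[
e_1\le\frac{n\ln(1/c)}{M(n-M)}=o(1),
\]
and likewise $e_2=o(1)$. These bounds do not involve $L$.

\emph{Step 4: the potential bound \eqref{eq:c}.} Let $P'$ be the law under which $(Z,X_Q,Y_Q)$ is drawn from $\tP$, and each $T_j$ is then drawn from $\tP(\cdot|T^{j-1},X_Q,Z)$ or $\tP(\cdot|T^{j-1},Y_Q,Z)$, according to who speaks. Undefined conditional pmfs are chosen arbitrarily. Let $w'_{z,t}$ be the corresponding vectors, and let $\nu_z$ be the pmf of $(X_Q,Y_Q)$ given $Z=z$. Applying part 2 of Lemma \ref{le:pot} at every node of the protocol tree gives
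\begin{equation}\label{eq:legit}
\sum_{z,t}\Psi(w'_{z,t})\le\tE\,\Psi(\nu_Z).
\end{equation}
As laws of $(Z,X_Q,Y_Q,T)$, the measures $\tP$ and $P'$ satisfy
\[
e_1+e_2=D(\tP\|P')+\tE\,\chi(\nu_Z),\qquad\text{where}\quad\chi(\nu)=D(\nu_{Y|X}\|\mu_{Y|X}|\nu_X)+D(\nu_{X|Y}\|\mu_{X|Y}|\nu_Y).
\]
The function $\chi$ is continuous on the pmfs supported on $\{00,01,10\}$. It vanishes only if $\nu_{00}=s\nu_{01}=s\nu_{10}$, that is, only at $\mu$. So $\nu_Z\to\mu$ in probability, and the right side of \eqref{eq:legit} is $\Psi(\mu)+o(1)$.

By Pinsker's inequality, $\sum_{z,t}\|w_{z,t}-w'_{z,t}\|_1=o(1)$. Since $\Psi$ is continuous and homogeneous, for each $\eta>0$ there is a constant $A$ such that
\[
|\Psi(w)-\Psi(w')|\le\eta(\|w\|_1+\|w'\|_1)+A\|w-w'\|_1\qquad\text{for all }w,w' .
\]
Replacing $w'$ by $w$ thus changes the left side of \eqref{eq:legit} by $o(1)$. This proves \eqref{eq:c}.
\end{proof}

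\subsection{Converse proofs of Theorems \ref{thm:dense} and \ref{thm:sparse}}
Take a randomized protocol with errors $\epsilon_0,\epsilon_1$, and fix $\delta<\delta'<1$. On average over its deterministic protocols, $p_0\ge1-\epsilon_0$ and $p_1\le\epsilon_1$. One of them therefore satisfies
\[
\delta'p_0-p_1\ge c:=\tfrac12(\delta'-\delta)(1-\epsilon_0).
\]
It has $p_0\ge c$ and $p_1/p_0\le\delta'$. Apply Lemma \ref{le:main}, let $n\to\infty$ and $\delta'\downarrow\delta$, and take the supremum over $\theta$ and $s$. This proves Theorem \ref{thm:dense}.

For Theorem \ref{thm:sparse}, fix $s$ and $\eta>0$, and restrict the universe to $n'=\lfloor(1-\eta)(s+2)k\rfloor$ elements. This is possible since $n/k\to\infty$. Extend the protocol arbitrarily to larger sets. Under the two distributions that define $p_0$ and $p_1$, both sets have at most $k$ elements with probability $1-o(1)$. The averages of $p_0$ and $p_1$ thus obey the same bounds up to $o(1)$, and the same argument gives
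\[
\liminf\frac1kR_{n,k}(\epsilon_0,\epsilon_1)\ge(1-\eta)\,\frac{\Gamma(s,\delta)}{s\ln2}.
\]
Let $\eta\to0$ and $s\to\infty$, and use Lemma \ref{le:limit}.

\appendix
\section{The stopping boundary and the proof of Lemma \ref{le:V}}\label{apx:V}
\emph{Existence.} The function $\ell(u,v)=\int_0^1\frac{dt}{1+v+t(u-v)}$ is smooth and positive. So \eqref{eq:ode} has a unique local solution, which is strictly decreasing and depends continuously on $\theta$. For $v<\theta$ we have $U>\theta>v$ and
\[
\Big|\frac{d}{dv}\ln(1+U)\Big|\le\frac{\theta}{v(\theta-v)}\ln(1+U).
\]
By Gronwall's inequality, the solution extends to all of $(0,\theta]$. We use \eqref{eq:ode} in the form
\begin{equation}\label{eq:ode2}
v\,g''(U)\,U'=\ell(U,v).
\end{equation}

\emph{Part 1.} Let $B(u,U)=g(U)+(u-U)g'(U)-g(u)$, which is nonnegative since $g$ is concave. In the first case of \eqref{eq:V}, we have $V=\phi-\kappa+vB(u,U)$. Put
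\[
\Delta(v)=vB(v,U)=v\,[\ln(1+U)+vg'(U)-g(v)].
\]
By \eqref{eq:ode2},
\[
\Delta'(v)=B(v,U)+v\,[g'(U)-g'(v)]-\ln\frac{1+U}{1+v}=2v\,[g'(U)-g'(v)]=-J'(v).
\]
Since $\Delta(\theta)=0$, we get
\begin{equation}\label{eq:Delta}
\Delta(v)=\kappa-J(v).
\end{equation}
Thus $V(v,v)=2vg(v)-J(v)$, whose derivative is $2g(v)+2vg'(U)=2m(v)$.

\emph{Part 2.} The bound $V\ge\phi-\kappa$ follows from $B\ge0$. For $v\le u\le U$, the function $B(u,U)$ decreases in $u$. So $vB(u,U)\le\Delta(v)\le\kappa$, and $V\le\phi$. Finally, $V$ increases in $u$ for $u\ge v$, and $V(v,v)$ increases from its limit $0$ at $v=0$. So $V\ge0$.

\emph{Part 3.} We first check that $V$ is continuously differentiable. The term $vB(u,U)$ and its gradient vanish on the curve $u=U(v)$, including at $(\theta,\theta)$. In the first case of \eqref{eq:V}, we have $V(u,v)=V(v,v)+(u-v)m(v)$. By part 1,
\[
\partial_uV=m(v),\qquad\partial_vV=m(v)+(u-v)m'(v).
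\]
These agree on the diagonal, so the symmetric extension is $C^1$.

A line parallel to an axis meets the diagonal, the curve and its mirror image in finitely many points. It therefore suffices to check the second derivatives on the open pieces. Where $V=\phi-\kappa$, they are negative because $g$ is concave. In the first case of \eqref{eq:V}, we have $\partial_u^2V=0$ and $\partial_v^2V=(u-v)m''(v)$. It remains to show that $m''\le0$.

Write $\ell=\ell(U,v)$. By \eqref{eq:ode2}, $m'=g'(v)+g'(U)+\ell$. The partial derivatives of $\ell$ satisfy
\[
(U-v)\,\partial_u\ell=\frac1{1+U}-\ell,\qquad(U-v)\,\partial_v\ell=\ell-\frac1{1+v}.
\]
Using \eqref{eq:ode} again,
\begin{align*}
(U-v)\,m''&=-\frac{U-v}{v(1+v)}+\frac{(U-v)\ell}{v}+\ell-\frac1{1+v}-\frac{U\ell}{v}+\frac{U(1+U)\ell^2}{v}\\
&=\frac{U}{v(1+v)}\Big[(1+U)(1+v)\,\ell^2-1\Big].
\end{align*}
Now $1/\ell$ is the logarithmic mean of $1+U$ and $1+v$, which is at least their geometric mean. So the bracket is nonpositive. \qed

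\section{Proof of Lemma \ref{le:limit}}\label{apx:limit}
For $0<z\le1$, put $\hat U_\theta(z)=U_\theta(\theta z)/\theta$ and $\hat J_\theta(z)=J_\theta(\theta z)/\theta$. The equation for $\hat U_\theta$ depends smoothly on $1/\theta$. At $1/\theta=0$ it reads
\[
\hat U'=-\frac{\hat U^2\ln(\hat U/z)}{z(\hat U-z)},\qquad\hat U(1)=1 .
\]
In terms of $t=\ln(\hat U/z)$, this is
\begin{equation}\label{eq:t}
\frac{d\ln z}{dt}=-\frac{e^t-1}{(1+t)e^t-1}.
\end{equation}
As $t$ runs from $0$ to $\infty$, $z$ decreases from $1$ to $0$. So $\hat U$ exists on $(0,1]$, and $\hat U_\theta\to\hat U$ pointwise as $\theta\to\infty$. By \eqref{eq:J}, $\hat J_\theta'$ lies in $[0,2]$ and tends to $2(1-e^{-t})$. Hence $\hat J_\theta$ converges uniformly to a function $\hat J$ with $\hat J(0)=0$ and
\[
\hat J'(z)=2(1-e^{-t}),\qquad\hat J(1)-\hat J(z)=z\,(t+e^{-t}-1).
\]
The second identity is the limit of \eqref{eq:Delta}.

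We have
\[
\frac{\Gamma(s,\delta)}{s}=\sup_{0<z\le1}\frac{\hat J_{s/z}(z)-\delta\hat J_{s/z}(1)}{z}.
\]
As $s\to\infty$, the numerator converges uniformly in $z$. For large $s$ it is positive at $z=1$, and negative on a fixed neighborhood of $z=0$. So $\Gamma(s,\delta)/s$ tends to the maximum of $G(z)=(\hat J(z)-\delta\hat J(1))/z$.

The derivative $G'(z)$ has the sign of $N(z)-(1-\delta)\hat J(1)$, where
\[
N(z)=z\hat J'(z)+\hat J(1)-\hat J(z)=z\,(1+t-e^{-t}).
\]
The first expression shows that $N(z)\to\hat J(1)$ as $z\to0$. The second, with \eqref{eq:t}, gives $d\ln N/dt=2/((1+t)e^t-1)$. Therefore
\[
N=\hat J(1)\exp\Big(-\int_t^\infty\frac{2\,dt'}{(1+t')e^{t'}-1}\Big).
\]
The integral decreases from $\infty$ to $0$ on $t>0$, so $G$ is largest at the point where $t=\tau$. There $G=\hat J'=2(1-e^{-\tau})$. \qed

\end{document}
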